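\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\w}{\wedge}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\id}{id}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Elliptic and trigonometric structure of\\ quadratic Poisson tensors in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quadratic Poisson tensor of maximal rank defines a generically symplectic structure on a projective space. We study such structures on any Fano manifold, assuming that the degeneracy divisor is log canonical. The deepest strata of this divisor, on a suitable blow-up, are shown to be isogenous to products of elliptic curves. This determines the type of the Hodge structure on the second cohomology of the open leaf. It also splits the tensor into compatible Poisson tensors: a trigonometric one, and one for each isogeny class of elliptic curves. The main step is a theorem on affine log Calabi--Yau pairs: the Albanese variety of a stratum has no simple factor of dimension greater than one.
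\end{abstract}

\section{Introduction}

A quadratic Poisson tensor $\Lambda$ of $\C^3$ determines a cubic form $f$ by
\begin{equation}\cE\w\Lambda=f\,\p_{123},\label{cubic}\end{equation}
where $\cE$ is the Euler field. When $f\neq0$, the curve $f=0$ divides the list of Dufour and Haraki \cite{DH} into three parts. The curve may be smooth (the \emph{elliptic} case), singular with only nodes (the \emph{trigonometric} case), or more singular (the \emph{rational} case). Masmoudi and Poncin \cite{MP}, and Ammar and Poncin \cite{AP}, compute Poisson cohomology by reading off from this list a decomposition of $\Lambda$ into compatible tensors, one of them induced by an $r$-matrix.

There is no such list in more than four variables; for four variables, see \cite{CL,LPT}. Diagonal tensors and the elliptic tensors of Feigin and Odesskii \cite{FO} exist in every dimension, and they suggest an analogue of the trichotomy of Belavin and Drinfeld for $r$-matrices \cite{BD}. But a quadratic tensor need not come from an $r$-matrix, and one could imagine families built on Jacobians of higher genus or on other abelian varieties. We prove that this does not happen in the following setting.

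Let $X$ be a Fano manifold of dimension $2N$, and $\pi$ a Poisson tensor of $X$ with $\pi^N\neq0$. Let $D$ be the divisor of $\pi^N$, and $U=X\setminus D$ the open leaf. A quadratic tensor $\Lambda$ of $\C^n$ provides such data on $\PP^{n-1}$ if $n=2N+1$ and $\cE\w\Lambda^N\ne0$, and on $\PP^n$ if $n=2N$ and $\Lambda^N\neq0$. We assume that $(X,D)$ is log canonical. This is an open condition, which holds for every tensor that degenerates to a diagonal one of maximal rank. For $N=1$ it excludes exactly the rational case.

We attach to $\pi$ an abelian variety $Z$ of dimension $g\le N$, and show that
\begin{equation}Z\sim E_1^{g_1}\times\dots\times E_s^{g_s},\qquad \pi=\pi_0+\pi_1+\dots+\pi_s.\label{main}\end{equation}
Here $\sim$ denotes isogeny, the $E_\alpha$ are pairwise non-isogenous elliptic curves, and the $\pi_\alpha$ are pairwise compatible Poisson tensors of ranks $2N-2g,2g_1,\dots,2g_s$. In particular, an indecomposable tensor is either trigonometric ($g=0$) or attached to a single elliptic curve ($Z\sim E^N$). In the trigonometric case, $\pi$ is a diagonal $r$-matrix induced tensor in local coordinates on a blow-up of $X$. Moreover, the group $H^2(U)$, which is the second Poisson cohomology group of the open leaf, is built from Tate structures and elliptic curves only.

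Earlier results restrict the singularities of $D$ much more. Lima and Pereira \cite{LP} show that simple normal crossings and Picard number one force the diagonal structure in high dimension. Pym \cite{Py} finds elliptic curves at the singular points that satisfy a transversality condition, and classifies the tensors of $\PP^4$ having only such singular points. Matviichuk, Pym and Schedler \cite{MPS} describe the deformations of normal crossing structures. Closest to our point of view is Harder \cite{Ha}, who relates the Hodge weight of the symplectic form to the depth of a simple normal crossing divisor. He makes no positivity assumption, and in that generality every abelian variety occurs as a deepest stratum.

Section 2 constructs $Z$, which is the source of $(X,D)$ in the sense of Koll\'ar \cite{Ko}, and proves that it is abelian. Section 3 contains the main step, Theorem \ref{strata}, whose statement involves no Poisson tensor. Subsection 4.1 draws the cohomological consequences, and Subsection 4.2 proves (\ref{main}), see Theorem \ref{structure}. Section 5 gives examples showing that all products of elliptic curves occur.

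Our results concern the structure of the tensors and their cohomology in degree two. They do not give a list of tensors, nor the Poisson cohomology in all degrees, and we prove nothing new in the rational case.

\section{Log Calabi--Yau pairs}

\subsection{Definition}

We work over $\C$ and use the terminology of \cite{KM,Ko} for singularities of pairs (klt, plt, dlt, lc). A \emph{log Calabi--Yau pair} will be a projective dlt pair $(Y,\Delta)$ with $\Delta=\sum\Delta_i$ reduced and $K_Y+\Delta\sim0$. We call it \emph{affine} if $Y$ is $\Q$-factorial and some divisor
\begin{equation}L=\textstyle\sum m_i\Delta_i,\qquad m_i>0,\label{L}\end{equation}
is ample. Its \emph{strata} are $Y$ and the irreducible components of the intersections of the $\Delta_i$. We write $Y^{\rm snc}$ for the open set where the pair has simple normal crossings. It contains the generic point of every stratum, and its complement has codimension at least two.

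By adjunction \cite[4.16, 4.19]{Ko}, every stratum $W$ is normal and $(W,\Delta_W)$ is a log Calabi--Yau pair, where $\Delta_W$ is the sum of the strata of codimension one in $W$. The different has no fractional part, because $K_Y+\Delta$ is Cartier. Hence a minimal stratum $Z$ is \emph{$K$-trivial}, by which we mean that it is projective, has canonical singularities, and satisfies $K_Z\sim0$. All minimal strata are birational to each other \cite[4.40]{Ko}.

We shall often use the following \emph{extension theorem} \cite[Theorems 1.4, 1.5]{GKKP}. Let $(V,\Theta)$ be an lc pair, with $\Theta$ reduced and $V\setminus\Theta$ klt. Consider a form that is regular on the smooth locus of $V\setminus\Theta$ and logarithmic at the generic points of $\Theta$. Its pull-back to any log resolution is then logarithmic, with poles only over $\Theta$. The case $\Theta=0$ is included.

The Albanese variety of a projective variety is that of a resolution. An abelian variety is \emph{of elliptic type} if it is isogenous to a product, possibly empty, of elliptic curves.

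\subsection{Application to Poisson tensors}\label{model}

Let $X$ be a Fano manifold and $D$ an anticanonical divisor such that $(X,D)$ is lc. Set $U=X\setminus D$. Choose a $\Q$-factorial dlt modification $\mu:(Y,\Delta)\to(X,D)$, see \cite[1.34--1.36]{Ko}. Then $K_Y+\Delta\sim0$, and every exceptional divisor is a component of $\Delta$ and lies over $D$. Since $X$ is smooth, $\mu$ is an isomorphism over $U$, and there is an effective exceptional divisor $G$ such that $-G$ is $\mu$-ample \cite[2.62]{KM}. For large $k$, the divisor $k\mu^*D-G$ is ample and has the form (\ref{L}). So $(Y,\Delta)$ is an affine log Calabi--Yau pair.

Assume now that $D$ is the divisor of $\pi^N$, and let $\sigma$ be the symplectic form of $U$. We set $\sigma^\flat(v)=\iota_v\sigma$ and $\pi^\sharp=(\sigma^\flat)^{-1}$. As $D$ is reduced, the closed form $\sigma$ has simple, hence logarithmic, poles at the generic points of $D$. By the extension theorem it is logarithmic on $Y^{\rm snc}$. The divisor of $\sigma^N$ is $-\Delta$, so that
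$$\pi^\sharp:\Omega^1(\log\Delta)\longrightarrow T(-\log\Delta)$$
is an isomorphism over $Y^{\rm snc}$.

By normality, the bracket extends to $Y$. Likewise, if $x$ is a local equation of a Cartier divisor supported on $\Delta$, then $\pi^\sharp(dx/x)$ is a regular vector field. These fields, as well as the Hamiltonian fields, are logarithmic on $Y^{\rm snc}$ and hence tangent to all strata.

The next proof uses the fact that the anchor annihilates the Chern class of a Poisson line bundle. This principle is due to Polishchuk \cite{Po} and is developed in \cite{GP,DPPT}.

\begin{prop}\label{abelian}
Let $Z$ be a minimal stratum of dimension $g$. Let $\Delta_1,\dots,\Delta_l$, $l=2N-g$, be the components containing it, with equations $x_1,\dots,x_l$ at its generic point. Then $\pi$ vanishes on $Z$, and $Z$ is an abelian variety. The fields $\zeta_i=\pi^\sharp(dx_i/x_i)|_Z$ are translation invariant and span $\Lie Z$. In particular, $g\le N$.
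\end{prop}

\begin{proof}
Let $\pi_Z$ be the induced Poisson structure. It vanishes if $g<2$, so assume first that $g\geq2$. Let $\Omega$ be a generator of $K_Z$, and set $\gamma=\iota_{\pi_Z}\Omega$.

We may take $L$ very ample. Let $u_a$ be local equations of the divisor $L$, and let $h_a$ be local potentials of a Fubini--Study form $\omega$, normalized by $h_a-h_{a'}=\log|u_a/u_{a'}|^2$. The expressions
$$\Xi=\pi^\sharp(du_a/u_a)|_Z-\pi_Z^\sharp(\p h_a)$$
glue to a smooth vector field on the smooth locus of $Z$. Up to constant factors, $\iota_\Xi\Omega$ is locally the sum of a regular $(g-1)$-form and of $\p h_a\w\gamma$. By the extension theorem, $\gamma$ extends holomorphically and $\iota_\Xi\Omega$ extends smoothly to a resolution $\tilde Z$. Furthermore $\bar\p(\iota_\Xi\Omega)$ is a nonzero multiple of $\omega\w\gamma$. Since $\gamma$ is closed, Stokes' theorem gives
$$\int_{\tilde Z}\omega^2\w\gamma\w\bar\gamma=0.$$
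The integrand has constant sign, and $\omega>0$ on a dense open set. Hence $\gamma=0$ and $\pi_Z=0$.

It follows that $\frac1k\pi^\sharp(dx/x)|_Z$ does not depend on the choice of a local equation $x$ of a Cartier multiple $k\Delta_i$. Thus $\zeta_i$ is a global vector field on $Z$. At a general point of $Z$, the composite $\Omega^1(\log\Delta)\to T(-\log\Delta)\to T_Z$ is onto and kills the differentials of regular functions. So the $\zeta_i$ span $T_Z$ there, and $\Aut^0(Z)$ has an open orbit. This group is an abelian variety, since $Z$ is not uniruled. The open orbit is therefore all of $Z$.
\end{proof}

\section{Strata of an affine log Calabi--Yau pair}

\subsection{Translations of $K$-trivial varieties}\label{transl}

Let $Z$ be $K$-trivial. The group $\Aut^0(Z)$ is an abelian variety isogenous to $\Alb(Z)$, see \cite[Theorem 8.3]{Ka} and \cite{Xu}. Its stabilizers are finite, being both linear and complete. We denote by $B=B(Z)$ the sum of its simple abelian subvarieties of dimension at least two. Thus $B=0$ if and only if $\Alb(Z)$ is of elliptic type. Every homomorphism from $B$ to an abelian variety of dimension at most one is zero.

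\begin{lem}\label{bir}
A birational map $\phi:Z\dashrightarrow Z'$ between $K$-trivial varieties is equivariant for an isomorphism $\phi_*:B(Z)\to B(Z')$. It restricts to an isomorphism between invariant dense open subsets.
\end{lem}

\begin{proof}
Contraction with a volume form identifies the vector fields of $Z$ with the forms of degree $\dim Z-1$ on its smooth locus. By the extension theorem, these are the holomorphic forms of the same degree on a resolution. Hence $\phi$ identifies the vector fields of $Z$ and $Z'$. It intertwines their flows, and so induces an isomorphism $\Aut^0(Z)\simeq\Aut^0(Z')$. The largest open set on which $\phi$ is an open immersion is then invariant.
\end{proof}

For a $\Q$-Cartier class $M$ on $Z$, we write $M_B$ for the numerical class of its pull-back by an orbit map $B\to Z$. This class does not depend on the orbit.

Given a smooth curve $C\subset B$, we call the map $C\ni c\mapsto cz$, for general $z\in Z$, a \emph{general translate} of $C$. By a dimension count, it avoids any given closed subset of codimension at least two. It also avoids any given proper closed $B$-invariant subset. An example of the latter is the union of the curves contracted by a generically finite morphism from $Z$ to a projective variety, since $B$ preserves numerical classes of curves.

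\subsection{Forecast}

Suppose that a minimal stratum $Z$ has $B\neq0$. By (\ref{L}), the ample class $L|_Z$ is a positive combination of the normal bundles of the $\Delta_i$ that contain $Z$. So one of these bundles has positive degree along $B$. We leave $Z$ in that direction, inside a stratum $W$ of dimension $\dim Z+1$.

As in the theory of $\PP^1$-links \cite[Section 4.4]{Ko}, $W$ is birational to a Fano fibration. For a cubic in the plane, the fibre is a surface and there is nothing beyond $Z$. We shall exclude this possibility, and all fibres of higher dimension, because $B$ has no elliptic factor. The fibres are therefore lines, and they lead to a minimal stratum on which $L$ has smaller volume along $B$. This cannot go on indefinitely.

\subsection{Passage to an adjacent stratum}

\begin{lem}\label{ruled}
Let $\Sigma\to C$ be a smooth projective surface with general fibre $F\simeq\PP^1$. Let $s_0,s_1$ be disjoint sections, and $M$ a nef divisor. Then
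$$M\cdot s_0-M\cdot s_1\ \ge\ (M\cdot F)\,s_0^2.$$
\end{lem}

\begin{proof}
Write $M\equiv(M\cdot F)s_0+kF+V$, where $V$ is supported on the fibre components that do not meet $s_0$. These components have a negative definite intersection matrix, and $V\cdot\Gamma=M\cdot\Gamma\geq0$ for each of them. Hence $V\le0$. We get $M\cdot s_0=(M\cdot F)s_0^2+k$ and $M\cdot s_1=k+V\cdot s_1\le k$.
\end{proof}

\begin{prop}\label{wall}
Let $(Y,\Delta)$ be an affine log Calabi--Yau pair, with $L$ as in (\ref{L}). Let $Z$ be a minimal stratum such that $B=B(Z)$ has dimension $b>0$. Assume that $(\Delta_i)_B\cdot L_B^{b-1}>0$ for some component $\Delta_i\supset Z$. Then there is a minimal stratum $Z'$ such that $B'=B(Z')$ has dimension $b$ and $L_{B'}^b<L_B^b$.
\end{prop}

\begin{proof}
Note that $b\geq2$. Fix a smooth complete intersection curve $C\subset B$ whose class is a positive multiple of $L_B^{b-1}$.

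\medskip
\emph{Step 1: a Mori fibre space.} Intersect the components of $\Delta$, other than $\Delta_i$, that contain $Z$. Let $W$ be the irreducible component of this intersection through $Z$ (if there is nothing to intersect, $W=Y$). By minimality, $Z$ is disjoint from the other components of $\Delta_W$, and $\Delta_i|_W=Z$ near $Z$. Let $(W_0,\Theta_0)$ be a small $\Q$-factorialization of $(W,\Delta_W)$, see \cite[1.37]{Ko}, and let $Z_0$ be the transform of $Z$.

For small $\varepsilon>0$, the pair $(W_0,\Theta_0-\varepsilon Z_0)$ is dlt. Its log canonical class $-\varepsilon Z_0$ is not pseudoeffective. By \cite{BCHM}, a minimal model program with scaling ends with a Mori fibre space:
$$W_0\dashrightarrow W_1\dashrightarrow\dots\dashrightarrow W_r\stackrel{\rho}{\longrightarrow}T.$$
Each extremal ray is positive on the transform $Z_k$ of $Z_0$. Hence $Z_k$ is never contracted, and $Z_r$ is $\rho$-ample. The $W_k$ are $\Q$-factorial and klt. The transforms $\Theta_k$ satisfy $K_{W_k}+\Theta_k\sim0$, and all the pairs $(W_k,\Theta_k)$ are crepant birational.

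The normalization of $Z_k$, endowed with its different, is thus crepant birational to $(Z,0)$, and so it is klt. Being effective and integral, the different vanishes. By inversion of adjunction \cite[4.9]{Ko}, $(W_k,\Theta_k)$ is plt near $Z_k$. Consequently $Z_k$ is $K$-trivial and disjoint from the other components of $\Theta_k$. Moreover $W_k$ is smooth at the codimension one points of $Z_k$, since a plt surface singularity of index $m$ contributes $1-1/m$ to the different.

By Lemma \ref{bir}, $B$ acts on every $Z_k$, and the maps $Z_k\dashrightarrow Z_{k+1}$ are isomorphisms near a general orbit. Let $n_k$ be the degree of $Z_k|_{Z_k}$ on a general translate of $C$. By assumption $n_0>0$. On a common resolution of $W_k$ and $W_{k+1}$, the pull-back of $Z_{k+1}$ minus that of $Z_k$ is effective and exceptional over $W_{k+1}$, by the negativity lemma. It does not contain a general translate of $C$. Therefore
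\begin{equation}0<n_0\le n_1\le\dots\le n_r.\label{degrees}\end{equation}

\medskip
\emph{Step 2: the general fibre of $\rho$ is a curve.} Assume that a general fibre $\Phi=\rho^{-1}(t)$ has dimension at least two. We claim that $\Theta_r=Z_r$. Indeed, another component would be $\rho$-ample or $\rho$-trivial. In the first case it would meet $Z_r$ inside $\Phi$. In the second it would contain a contracted curve, and this curve meets $Z_r$.

So $\Phi$ is a klt Fano variety, and $S=Z_r\cap\Phi$ is a normal, connected, anticanonical divisor. The exact sequence $0\to\cO(K_\Phi)\to\cO_\Phi\to\cO_S\to0$ gives
$$\dim\Pic^0(S)=h^1(\cO_S)\le h^1(\cO_\Phi)+h^{\dim\Phi-2}(\cO_\Phi)\le1.$$
The map $Z_r\to T$ has connected fibres. By Blanchard's lemma \cite[4.2.1]{BSU}, $B$ acts on $T$ so that this map is equivariant.

Pull back a Cartier multiple of $Z_r|_{Z_r}$ by the action map $S\times B\to Z_r$. The resulting line bundle defines a homomorphism $B\to\Pic^0(S)$, which must vanish. The bundle is therefore an external tensor product. Its first factor is ample, and its second factor has positive degree on $C$ by (\ref{degrees}). It is thus ample on $S\times C$.

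Consider now
$$V=\{(w,c)\in W_r\times C:\ \rho(w)=ct\},\qquad H=V\cap(Z_r\times C).$$
As $V$ is a general fibre of $(w,c)\mapsto c^{-1}\rho(w)$, it is klt and
$$K_V+H\sim q^*K_C,$$
where $q:V\to C$ is the projection. The fibres of $q$ are connected, so $V$ is irreducible. The map $(s,c)\mapsto(cs,c)$ identifies $S\times C$ with $H$. We have just seen that $H|_H$ is ample, so that $H$ is nef and big.

The Kawamata--Viehweg theorem now gives $H^1(V,q^*K_C)=0$. But $q$ has a section $c\mapsto(cs,c)$, and hence $H^1(C,K_C)\neq0$ injects into this group. This is a contradiction. (The obstruction is the one that prevents a relative anticanonical divisor from being nef and big, compare \cite{AD}.)

\medskip
\emph{Step 3: the second stratum.} The map $W_r\dashrightarrow W_0$ is an open immersion outside a subset of codimension at least two. A general fibre of $\rho$ avoids this subset. It lifts to a smooth rational curve $F\subset W_0$ that meets $\Theta_0$ transversally in two points, at least one of them on $Z_0$. Sending one point to the other defines a birational map $\phi$ from $Z$ to a component $Z'$ of $\Delta_W$. We allow $Z'=Z$, in which case $\phi$ is a nontrivial involution.

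Being birational to $Z$, the stratum $Z'$ has $H^0(K_{Z'})\neq0$. Since $K_{Z'}\sim-\Delta_{Z'}$, it is minimal. Lemma \ref{bir} provides an isomorphism $\phi_*:B\to B'$.

We claim that, near a general translate of $C$ in $Z_0$, the varieties $W_0$ and $Z_0$ are smooth, the map $\rho_0:W_0\dashrightarrow T$ is a morphism, and $\rho_0|_{Z_0}$ is \'etale. Smoothness follows from Step 1.

For the second assertion, it suffices to check that a general translate of $C$ in $Z_k$ avoids the flipping locus $R\subset W_k$, whenever the next step is a flip. Let $\Gamma$ be a component of $R\cap Z_k$ of codimension one in $Z_k$. As $R$ has codimension at least two in $W_k$, $\Gamma$ is a component of $R$, and so it is covered by contracted curves. These curves lie in $Z_k$. By Subsection \ref{transl}, a general translate avoids $\Gamma$, as well as the smaller components of $R\cap Z_k$.

For the third assertion, we examine $Z_r\to T$, which has degree one or two. A general translate avoids the contracted curves and any subset of codimension two. There remain the ramification divisors, which occur only if $Z'=Z$, and which are pointwise fixed by $\phi$. We show that such a divisor $\Gamma$ is $B$-invariant.

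If not, $B\Gamma=Z_r$. For general $x\in\Gamma$, the set $\{a\in B:ax\in\Gamma\}$ has codimension at most one at the identity. Near the identity its elements satisfy $\phi_*(a)x=\phi(ax)=ax$. Since stabilizers are finite, the kernel of $\phi_*-\id$ has codimension at most one. Hence $\phi_*=\id$. But then $\phi$ fixes a general point of $B\Gamma=Z_r$, which is absurd. The claim is proved.

\medskip
\emph{Step 4: comparison of volumes.} Take $z\in Z_0$ general. By Step 3, the locus
$$\{(w,c)\in W_0\times C:\ \rho_0(w)=\rho_0(cz)\}$$
is a smooth surface near the curve $s_0=\{(cz,c)\}$, and it meets $Z_0\times C$ transversally along $s_0$. Let $\Sigma$ be a resolution of the closure of this surface that is an isomorphism near $s_0$. The general fibre of $\Sigma\to C$ is a curve $F$ as in Step 3. Transversality gives $s_0^2=n_0>0$.

The second boundary points of the fibres form a section $s_1\neq s_0$. Its image in $Y$ is $c\mapsto\phi_*(c)\phi(z)$. Near $s_0$, the preimage of $\Theta_0$ in $\Sigma$ is just $s_0$, so that $s_0\cap s_1=\emptyset$. The pull-back of $L$ to $\Sigma$ is nef and has positive degree on $F$. By Lemma \ref{ruled}, $L\cdot s_1<L\cdot s_0$.

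Let $L'$ be the pull-back of $L_{B'}$ by $\phi_*$. We have obtained $L'\cdot L_B^{b-1}<L_B^b$. View $L'$ and $L_B$ as positive Hermitian forms on $\Lie B$. The inequality says that the eigenvalues of the first with respect to the second have arithmetic mean less than one. Their product, which is $L_{B'}^b/L_B^b$, is then less than one as well.
\end{proof}

\subsection{Descent through the strata}

\begin{theo}\label{strata}
The Albanese variety of every stratum of an affine log Calabi--Yau pair is isogenous to a product of elliptic curves.
\end{theo}

\begin{proof}
Assume that some minimal stratum has $\dim B=b>0$. Among the finitely many minimal strata with this value of $b$, choose $Z$ such that $L_B^b$ is least. The only components of $\Delta$ that meet $Z$ are those that contain it. Hence
$$0<L_B^b=\sum_{\Delta_i\supset Z}m_i\,(\Delta_i)_B\cdot L_B^{b-1}.$$
One of the terms is positive, and Proposition \ref{wall} contradicts the choice of $Z$. This settles the case of minimal strata.

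Let now $W$ be any stratum and $W'$ a component of $\Delta_W$. The program of Step 1, run with $W'$ in place of $Z$, produces a Mori fibre space whose base is dominated by $W'$. Its general fibres are rationally connected \cite{Zh}, so that the Albanese map of $W$ factors through the base. Thus $\Alb(W')\to\Alb(W)$ is onto (this surjectivity is known, see \cite{BFPT}). We conclude by induction on $\dim W$.
\end{proof}

\begin{cor}\label{centres}
Let $D$ be an anticanonical divisor of a Fano manifold $X$, with $(X,D)$ lc. The Albanese variety of every lc centre, in particular of every component of $D$, is of elliptic type.
\end{cor}

\begin{proof}
Every lc centre is the image of a stratum of the pair $(Y,\Delta)$ of Subsection \ref{model}.
\end{proof}

\section{Cohomology and decomposition of the Poisson tensor}

We return to the data $X,\pi,D,U,\sigma,Y,\Delta$ of Subsection \ref{model}.

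\subsection{The second cohomology of the open leaf}

Let $(Y',\Delta')$ be a log resolution of $(Y,\Delta)$ that is an isomorphism over $Y^{\rm snc}$, with $Y'\setminus\Delta'=U$. By Deligne \cite{De}, the elements of $\cA=H^0(Y',\Omega^2(\log\Delta'))$ are closed, and $\cA=F^2H^2(U)$. The forms in $\cA\cap W_3$ are those without double residues; their residues are holomorphic.

\begin{prop}\label{hodge}
The Hodge structures $\Gr^W_2H^2(U,\Q)$ and $\Gr^W_4H^2(U,\Q)$ are of Tate type, and $\Gr^W_3H^2(U,\Q)$ is a direct sum of structures $H^1(E,\Q)(-1)$, with $E$ an elliptic curve.
\end{prop}

\begin{proof}
The weight four part always has type $(2,2)$. The weight two part is a quotient of $H^2(Y')$, and $h^{2,0}(Y')=h^{2,0}(X)=0$. In particular $\cA\cap W_3\simeq F^2\Gr_3^W$.

Residues define a morphism $\Gr^W_3\to\bigoplus H^1(\Delta_i')(-1)$, where we keep only the strict transforms $\Delta'_i$ of the components of $D$. A form in $\cA$ without residue along these divisors is holomorphic on $X$, and therefore zero. So the kernel has no part of type $(2,1)$, and it vanishes. It remains to apply Corollary \ref{centres}.
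\end{proof}

Since $\Gr_4^W$ has type $(2,2)$ and $\Gr^W_3=F^2\oplus\bar F^2$, every class in $H^2(U)$ lies in $(\cA\cap W_3)+\bar F^2+W_2$. We can therefore write
\begin{equation}\sigma=\sigma_*+\sum_E\sigma_E,\qquad[\sigma_*]\in\bar F^2+W_2.\label{split}\end{equation}
Here $E$ runs over finitely many isogeny classes, and $\sigma_E\in\cA\cap W_3$ belongs to the $E$-isotypic part of $\Gr^W_3$.

Fix a minimal stratum $Z$ and keep the notation of Proposition \ref{abelian}. Choose a Zariski open set $O\subset Y^{\rm snc}$ that meets $Z$, on which $\Delta_i=\{x_i=0\}$, and which meets no other component of $\Delta$. For $\tau\in\cA$ we write, on $\Delta_i\cap O$,
$$\Res_{\Delta_i}\tau=\sum_{j\ne i}c_{ij}(\tau)\frac{dx_j}{x_j}+\tilde\beta_i(\tau).$$
The $c_{ij}(\tau)$ are constants. The form $\tilde\beta_i(\tau)$ is regular on $\Delta_i\cap O$ and logarithmic at infinity. Let $\beta_i(\tau)$ be its restriction to $Z^\circ=Z\cap O$.

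\begin{lem}\label{res}
We have $c_{ij}(\sigma_E)=0$, and $\beta_i(\sigma_E)$ extends to a holomorphic form on $Z$ that belongs to the $E$-isotypic part of $H^1(Z)$. The class of $\beta_i(\sigma_*)$ lies in $\bar F^1H^1(Z^\circ)$.
\end{lem}

\begin{proof}
The first assertion holds because residue and restriction are morphisms of Hodge structures.

For the second, choose $\tau\in\cA$ with $[\sigma_*]-[\bar\tau]\in W_2$. The map $2\pi\sqrt{-1}\,\Res_{\Delta_i}$ is real and kills $W_2$. Hence $[\Res_{\Delta_i}\sigma_*]=-\overline{[\Res_{\Delta_i}\tau]}$ on the complement of the other components in $\Delta_i\cap O$. The classes $[dx_j/x_j]$ are purely imaginary, and taking one more residue shows that the terms containing them cancel. Restriction to a dense Zariski open subset is injective on $H^1$, so that $[\tilde\beta_i(\sigma_*)]=-\overline{[\tilde\beta_i(\tau)]}$ on $\Delta_i\cap O$. The right side lies in $\bar F^1$, and so does its restriction to $Z^\circ$.
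\end{proof}

\subsection{Application to the Poisson tensor}

\begin{theo}\label{structure}
Let $\pi$ be a generically symplectic Poisson tensor of a Fano manifold $X$ of dimension $2N$, with log canonical degeneracy divisor $D$.
\begin{enumerate}
\item The minimal strata of $(Y,\Delta)$ are isomorphic to a single abelian variety $Z$ of dimension $g\le N$. It is isogenous to $E_1^{g_1}\times\dots\times E_s^{g_s}$, for pairwise non-isogenous elliptic curves $E_\alpha$. Every minimal lc centre of $(X,D)$ is an image of $Z$ and lies in the zero locus of $\pi$.
\item There are Poisson tensors $\pi_0,\pi_1,\dots,\pi_s$ of $X$, whose ranks on $U$ are $2N-2g,2g_1,\dots,2g_s$, such that
$$\pi=\pi_0+\pi_1+\dots+\pi_s,\qquad[\pi_\alpha,\pi_{\alpha'}]=0.$$
The fields $\pi_\alpha^\sharp(dx_i/x_i)|_Z$ vanish for $\alpha=0$. For $\alpha>0$ they span the Lie algebra of the $E_\alpha$-isotypic factor of $Z$. The nonzero $\pi_\alpha$ define linearly independent classes in the Poisson cohomology space $H^2(X,\pi)$.
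\item If $g=0$, there are analytic coordinates on $Y$, centred at $Z$, and constants $a_{ij}$, such that $\pi=\sum_{i<j}a_{ij}\,x_i\p_i\w x_j\p_j$.
\end{enumerate}
\end{theo}

\begin{proof}
1. The minimal strata are birational abelian varieties, hence isomorphic. Theorem \ref{strata} gives their isogeny type. A minimal lc centre is the image of a stratum, and by minimality it is also the image of any minimal stratum contained in that one. Since $\mu$ is a Poisson map, Proposition \ref{abelian} shows that $\pi$ vanishes on it.

\medskip
2. For $\tau\in\cA$, consider the recursion operator $J_\tau=\pi^\sharp\tau^\flat$. It is an endomorphism of $T(-\log\Delta)$ over $Y^{\rm snc}$, self-adjoint for $\sigma$. The coefficients of its characteristic polynomial extend to $Y$, so they are constant. We compute them at a general point $z\in Z$.

Let $\mathsf V$ be the fibre of $T(-\log\Delta)$ at $z$, let $p:\mathsf V\to T_zZ$ be the projection, and set $\mathsf K=\ker p$ and $\theta_i=dx_i/x_i$. Modulo $T_z^*Z$,
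$$\tau^\flat(v)=\sum_{i,j}c_{ij}(\tau)\,\theta_i(v)\,\theta_j-\sum_i\beta_i(\tau)(pv)\,\theta_i.$$
By Proposition \ref{abelian}, $p\,\pi^\sharp$ kills $T_z^*Z$ and sends $\theta_i$ to $\zeta_i$. Hence
\begin{equation}pJ_\tau v=\sum_{i,j}c_{ij}(\tau)\,\theta_i(v)\,\zeta_j+M_\tau(pv),\qquad M_\tau=-\sum_i\zeta_i\otimes\beta_i(\tau).\label{M}\end{equation}
Apply this to $J_\sigma=\id$. Taking $v\in\mathsf K$ gives $\sum_jc_{ij}(\sigma)\zeta_j=0$ for all $i$, and then $M_\sigma=\id$. By (\ref{split}),
$$M_{\sigma_*}=\id-\sum_EM_{\sigma_E}.$$

Regard both sides as $1$-forms on $Z^\circ$ with values in $\Lie Z$. By Lemma \ref{res}, the right side is holomorphic on $Z$, and the class of the left side lies in $\bar F^1$. The map $H^1(Z)\to H^1(Z^\circ)$ is injective and strict, and $F^1\cap\bar F^1=0$ in $H^1(Z)$. Both sides therefore vanish. Since $M_{\sigma_E}$ kills all isotypic summands of $\Lie Z$ other than that of $E$, it is the projector onto this summand.

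Now take $\tau=\sum_{\alpha=1}^s\alpha\,\sigma_{E_\alpha}$ and $J=J_\tau$. As $c_{ij}(\tau)=0$, we have
$$J(\mathsf K)\subset\pi^\sharp(T_z^*Z)=\mathsf K^\perp\subset\mathsf K.$$
By (\ref{M}), $J$ acts on $\mathsf V/\mathsf K$ with eigenvalues $\alpha$ of multiplicities $g_\alpha$. Being self-adjoint, it acts on $\mathsf K^\perp\simeq(\mathsf V/\mathsf K)^*$ by the transpose. It is zero on $\mathsf K/\mathsf K^\perp$. So its eigenvalues are $0,1,\dots,s$, with multiplicities $2N-2g,2g_1,\dots,2g_s$.

Let $P_0,\dots,P_s$ be the projectors onto the generalized eigenspaces. They are polynomials in $J$ with constant coefficients, and their images are orthogonal for $\sigma$. The $2$-forms $\omega_\alpha=\sigma(P_\alpha\,\cdot\,,\cdot\,)$ are logarithmic on $Y^{\rm snc}$. By the extension theorem they belong to $\cA$, and so they are closed. Define $\pi_\alpha$ by $\pi_\alpha^\sharp=P_\alpha\pi^\sharp$. This bivector is regular in codimension one on $X$, hence everywhere.

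For all nonzero constants $t_\alpha$, the bivector $\sum t_\alpha\pi_\alpha$ is, on $U$, the inverse of the closed form $\sum t_\alpha^{-1}\omega_\alpha$. It is thus a Poisson tensor, and all the brackets $[\pi_\alpha,\pi_{\alpha'}]$ vanish. The assertion on the fields $\pi_\alpha^\sharp(\theta_i)|_Z$ follows from the action of $P_\alpha$ on $\mathsf V/\mathsf K$.

Finally, on $U$, the map $\sigma^\flat$ identifies the Poisson complex with the de Rham complex and sends $\pi_\alpha$ to $\pm\omega_\alpha$. The nonzero $\omega_\alpha$ are linearly independent in $\cA\subset H^2(U)$.

\medskip
3. Let $\sigma_c=\sum_{i<j}c_{ij}(\sigma)\,\theta_i\w\theta_j$. By the logarithmic Poincar\'e lemma, $\sigma-\sigma_c=d\eta$ near the point $Z$, with $\eta=\sum\eta_i\theta_i$ and $\eta_i$ holomorphic. We may assume that $\eta_i(Z)=0$. The forms $\sigma_t=\sigma_c+t\,d\eta$ all agree with $\sigma$ at $Z$, so they are nondegenerate there. The field $v_t$ defined by $\iota_{v_t}\sigma_t=-\eta$ is logarithmic, and hence vanishes at $Z$. As in Moser's lemma, its flow exists near $Z$ for $0\le t\le1$ and carries $\sigma_c$ to $\sigma$. The inverse of $\sigma_c$ has the required form.
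\end{proof}

Call $\pi$ \emph{indecomposable} if it is not the sum of two nonzero compatible Poisson tensors whose generic ranks add up to $\dim X$.

\begin{cor}\label{tri}
An indecomposable, generically symplectic Poisson tensor of a Fano manifold of dimension $2N$ is of exactly one of the following kinds.
\begin{enumerate}
\item \emph{Elliptic:} $(X,D)$ is lc, and $Z$ is isogenous to $E^N$ for a single elliptic curve $E$.
\item \emph{Trigonometric:} $(X,D)$ is lc, $Z$ is a point, and $\pi$ is diagonal in coordinates at this point.
\item \emph{Rational:} the log canonical threshold $c$ of $D$ is less than one, and the minimal lc centres of $(X,cD)$ are rationally connected.
\end{enumerate}
\end{cor}

\begin{proof}
In the lc case, only one of the tensors $\pi_\alpha$ is nonzero. Otherwise $-(K_X+cD)$ is ample. By subadjunction \cite{FG}, a minimal lc centre of $(X,cD)$ is then of Fano type, and so it is rationally connected \cite{Zh}.
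\end{proof}

\section{Examples}

\textbf{Three variables.} For the twisted tensors $\Lambda_4$, $\Lambda_8$, $\Lambda_{11}$, in the notation of \cite[Subsection 2.2]{AP}, the cubics (\ref{cubic}) are respectively
$$z\big((2a+b)xy+z^2\big),\qquad z\Big(\tfrac{3a+b}{2}(x^2+y^2)\pm z^2\Big),\qquad z\big((3a+1)x^2+bz^2\big).$$
For general parameters, the first two consist of a conic and a secant line and are trigonometric. The third consists of three concurrent lines and is rational.

\medskip
\textbf{Every product of elliptic curves occurs.} Let $f_1,\dots,f_k$ be cubic forms defining smooth curves $E_1,\dots,E_k$, which may be isogenous. Choose $m\in\{0,1\}$ so that $k+m$ is odd. On $(\C^3)^k\oplus\C^m$ consider the quadratic Poisson tensor
$$\Lambda=\sum_{j=1}^k\Pi_{f_j}+\sum_{i<j}a_{ij}\,\cE_i\w\cE_j.$$
Here $\Pi_{f_j}$ is the Jacobian tensor of $f_j$ on the $j$-th summand, and $\cE_1,\dots,\cE_{k+m}$ are the Euler fields of the summands. Since $\cE_j\w\Pi_{f_j}=3f_j\,\p_{123}$, the induced tensor of $\PP^{3k+m-1}$ is generically symplectic for general $a_{ij}$. Its divisor is $f_1\cdots f_k\,y^m=0$, where $y$ is the coordinate of $\C^m$.

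The projectivization of the sum of the $k$ tautological line bundles and of $\cO^m$ over $(\PP^2)^k$ maps birationally onto $\PP^{3k+m-1}$. Its coordinate divisors and the preimages of the $E_j$ form an anticanonical simple normal crossing divisor. So the degeneracy divisor is lc, and $Z=E_1\times\dots\times E_k$. The restriction on isogeny types in Theorem \ref{structure} is therefore optimal, already for quadratic tensors.

\medskip
\textbf{Positivity is needed.} Let $A$ be any abelian variety, with a basis $\eta_1,\dots,\eta_g$ of holomorphic $1$-forms. The form $\sum\frac{dx_i}{x_i}\w\eta_i$ is log symplectic on $A\times(\PP^1)^g$. Its polar divisor has simple normal crossings, and the minimal strata are copies of $A$. Thus Theorems \ref{strata} and \ref{structure} both fail without the ample divisor (\ref{L}).

\end{document}
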